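\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\rel}[1]{\mathbb{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CSP}{\mathrm{CSP}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\begin{document}

\title[Taylor subshifts and periodic CSP]{Taylor Subshifts, Periodic Points, and a Dichotomy for Periodic Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An instance of the periodic Constraint Satisfaction Problem is a finite list of constraints repeated along the lattice $\Z^d$. For $d\geq 2$ the problem contains the domino problem and is undecidable. We determine the finite templates for which it is decidable: they are exactly the templates whose core has a Taylor polymorphism. For $d=1$ the same condition separates polynomial time from PSPACE-completeness.

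Both results rest on a theorem in symbolic dynamics, which we prove using absorption. Every nonempty subshift closed under a Taylor operation, over $\Z^d$ or over any virtually polycyclic group, contains a periodic point.
\end{abstract}

\maketitle

\section*{Introduction}

In the Constraint Satisfaction Problem (CSP) over a finite template, one has to assign values to variables so that given tuples of variables fall into given relations of the template. The complexity of this problem is known for every template. It is solvable in polynomial time if the core of the template has a Taylor polymorphism~\cite{Bul17,Zhuk20}, and NP-complete otherwise~\cite{BJK05}.

This paper concerns the \emph{periodic} CSP. Here the variables are placed in the cells of $\Z^d$, and the instance consists of all translates of finitely many constraints. The oldest example is the domino problem. Wang~\cite{Wang} observed that it would be decidable if every tile set that tiles the plane did so periodically. Berger~\cite{Berger} proved that it is undecidable. In dimension one, periodic versions of NP-complete problems were shown to be PSPACE-complete by Orlin~\cite{Orlin}.

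The dependence on the template has been studied since the 1990s. Freedman~\cite{Fre98a} showed that periodic 2-SAT in the plane is decidable while periodic 3-SAT is not. He proposed that problems in P should remain decidable in such infinite limits, so that undecidability could serve as a certificate of hardness~\cite{Fre98b}. Marathe, Hunt, Rosenkrantz and Stearns~\cite{MHRS} analysed periodic versions of Schaefer's Boolean problems. Chen~\cite{Chen} considered arbitrary finite domains and found two families of templates for which the periodic CSP is solvable in polynomial time. To our knowledge, the classification of all finite templates has remained open.

A parallel line of work deals with subshifts that carry an algebraic structure. Kitchens and Schmidt~\cite{KS} proved that periodic points are dense in every $\Z^d$-subshift which is a group under cellwise multiplication, and they derived decidability results from this. Subshifts closed under other operations, such as those of a lattice, were studied by Salo and T\"orm\"a~\cite{ST}.

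We prove that any cellwise Taylor operation forces a periodic point. This holds for all subshifts, of finite type or not, and for all virtually polycyclic groups. As a consequence, the periodic CSP in dimension at least two is decidable exactly for Taylor templates. No complexity assumption is involved, so within the class of CSPs Freedman's test draws precisely the line of the finite dichotomy theorem. In dimension one we also bound the period by a polynomial, which gives a dichotomy between P and PSPACE-complete.

The method is that of Barto and Kozik~\cite{BK12}. Their Absorption Theorem says that a Taylor algebra either has an absorbing subuniverse or admits very few linked relations. We use it, in the ternary form due to Zhuk, to shrink the sets of values of infinitely many variables at once and in a periodic way. Their cyclic terms then remove the large prime factors from the period. Shrinking domains by absorbing subuniverses and congruence blocks is the strategy of~\cite{BK14,Zhuk20}. Our selection of subuniverses is modelled on the classical algorithm for 2-SAT~\cite{APT} and on the ordering of subsets by weight in~\cite{BK16,Brady}. The affine case is a duality argument of the kind used in~\cite{KS}.

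\subsection*{Organization of the paper}
Section~\ref{s:prelim} fixes the notation and states the results we quote. Section~\ref{s:points} proves the existence of periodic points, and Section~\ref{s:dich} derives the decidability dichotomy. Section~\ref{s:one} treats dimension one and ends with the limits of our results.

\section{Preliminaries}\label{s:prelim}

\subsection{Algebras and absorption}
All algebras are idempotent. In particular, singletons and congruence blocks are subuniverses. A subuniverse of $\alg A$ is \emph{proper} if it is nonempty and different from $A$. We write $R\leq_S\alg A_1\times\dots\times\alg A_k$ if $R$ is a subuniverse of the product that projects onto every factor. A relation $R\leq_S\alg A\times\alg B$ is \emph{linked} if it is connected as a bipartite graph. In any case, lying in the same component of this graph is a congruence on $\alg B$.

A subuniverse $C$ of $\alg A$ is \emph{$k$-absorbing} with respect to a $k$-ary term $t$ if $t(a_1,\dots,a_k)\in C$ whenever at most one $a_i$ lies outside $C$. A 2-absorbing subuniverse is also 3-absorbing.

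\subsection{Taylor algebras}
An idempotent term $t$ is a \emph{Taylor term} if, for every position $i$, it satisfies an identity $t(u_1,\dots,u_k)\approx t(v_1,\dots,v_k)$ in two variables with $u_i\neq v_i$. An algebra is \emph{Taylor} if it has such a term. The property passes to subalgebras, quotients and powers. We need four known facts about a finite algebra $\alg A$.

\begin{thm}[Bulatov and Jeavons~\cite{BJ01}]\label{t:nontaylor}
If $\alg A$ is not Taylor, then there are a subuniverse $B$ and a homomorphism $\pi$ from $\alg B$ onto an algebra on $\{0,1\}$ all of whose operations are projections.
\end{thm}

\begin{thm}[Barto and Kozik~\cite{BK12}]\label{t:cyclic}
If $\alg A$ is Taylor and $p>|A|$ is a prime, then $\alg A$ has a \emph{cyclic} term of arity $p$, that is, a term $c$ with $c(x_1,x_2,\dots,x_p)\approx c(x_2,\dots,x_p,x_1)$.
\end{thm}

\begin{thm}[Zhuk~\cite{Zhuk20}, see also~\cite{BBBKZ}]\label{t:center}
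Let $\alg A,\alg B$ be finite algebras with a common Taylor term and let $R\leq_S\alg A\times\alg B$. If $\alg B$ has no proper 2-absorbing subuniverse, then $\{a:\{a\}\times B\subseteq R\}$ is a 3-absorbing subuniverse of $\alg A$.
\end{thm}

An algebra $\alg A$ is \emph{abelian} if the diagonal is a block of a congruence of $\alg A^2$.

\begin{thm}[\cite{HM}, see also~\cite{BKS}]\label{t:abelian}
If $\alg A$ is Taylor and abelian, then $A$ carries an abelian group such that $x-y+z$ is a term operation of $\alg A$ and commutes with all operations of $\alg A$.
\end{thm}

We call an algebra with more than one element \emph{$p$-affine} if its universe is a vector space over $\F_p$ and $x-y+z$ is a term operation. Nonempty subuniverses of its finite powers are then affine subspaces. A finite simple abelian Taylor algebra is $p$-affine for some prime $p$. Indeed, if $p$ divides its size, then the relation $p(x-y)=0$ is a congruence other than equality, and so it is full.

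\subsection{Groups and shifts}
Throughout, $\Gamma$ is a virtually polycyclic group. The main example is $\Z^d$. Subgroups of $\Gamma$ are again virtually polycyclic, and we use the following properties of such groups (see~\cite{Segal} for background).

\begin{thm}\label{t:groups}
Let $\Lambda$ be a virtually polycyclic group.
\begin{enumerate}
\item[(G1)] $\Lambda$ is amenable: each of its continuous actions on a nonempty compact metric space preserves a Borel probability measure.
\item[(G2)] Every subgroup of $\Lambda$ is an intersection of subgroups of finite index \textup{(Mal'cev~\cite{Mal})}.
\item[(G3)] In a finitely generated $\F_p\Lambda$-module, every nonzero element lies outside some submodule of finite index \textup{(Jategaonkar~\cite{Jat}, Roseblade~\cite{Ros})}.
\item[(G4)] $\Lambda$ is finitely presented and has solvable word problem. It contains $\Z^2$ unless it is virtually cyclic.
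\end{enumerate}
\end{thm}

Let $n\geq1$ and $V=\Gamma\times\{1,\dots,n\}$. The elements of $V$ are \emph{variables}, and the set $\{g\}\times\{1,\dots,n\}$ is the \emph{cell} $g$. The group $\Gamma$ acts on $V$ by left multiplication and on $A^V$ by $(gx)_v=x_{g^{-1}v}$. A point of $A^V$ is \emph{periodic} if its stabilizer has finite index. For $\Gamma=\Z^d$ we say that it \emph{has period} $N$ if it is fixed by $(N\Z)^d$.

\begin{defi}
Let $\alg A$ be a finite algebra and let $\Lambda\leq\Gamma$ have finite index. A \emph{$\Lambda$-shift over $\alg A$} is a nonempty $\Lambda$-invariant subuniverse $X$ of $\alg A^V$ which is closed in the product topology.
\end{defi}

The \emph{list} $X_v$ is the projection of $X$ to the variable $v$. For $C\subseteq A$ we put $[v,C]=\{x\in X:x_v\in C\}$. This set is closed and open in $X$, and $g[v,C]=[gv,C]$ for $g\in\Lambda$.

\subsection{Periodic CSP}
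A \emph{template} is a finite relational structure $\rel D$ with finitely many relations. A \emph{periodic instance} is given by a number $n$ and finitely many constraints $R(v_1,\dots,v_k)$, where $R$ is a relation of $\rel D$ and $v_i\in V$. A \emph{solution} is a point of $D^V$ that satisfies $R(gv_1,\dots,gv_k)$ for each of these constraints and each $g\in\Gamma$. The problem $\CSP_\Gamma(\rel D)$ asks whether a solution exists. In the input, $n$ is written in unary and group elements are words in fixed generators.

Replacing $\rel D$ by its core affects neither the existence of solutions nor the existence of periodic solutions. We therefore assume that $\rel D$ is a \emph{core}, that is, all its endomorphisms are automorphisms. We call $\rel D$ \emph{Taylor} if the algebra $\alg D$ of its idempotent polymorphisms is Taylor. The solutions of a satisfiable periodic instance form a $\Gamma$-shift over $\alg D$.

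\section{Periodic points in Taylor shifts}\label{s:points}

Our first main result characterizes Taylor algebras by their shifts.

\begin{thm}\label{t:char}
Let $\alg A$ be a finite algebra and suppose that $\Gamma$ is not virtually cyclic. The following are equivalent.
\begin{itemize}
\item $\alg A$ is Taylor;
\item for every $n$, every $\Gamma$-shift over $\alg A$ contains a periodic point.
\end{itemize}
\end{thm}

Suppose that $\alg A$ is not Taylor and take $B$ and $\pi$ from Theorem~\ref{t:nontaylor}. Encode the tiles of an aperiodic Wang tile set~\cite{Berger} by strings of $n$ bits, and fix a subgroup $\Z^2\leq\Gamma$. Consider the points of $B^V$ whose image under $\pi$ is a correct tiling on every left coset of $\Z^2$. They form a $\Gamma$-shift without periodic points. The substance of Theorem~\ref{t:char} is the converse, which needs no restriction on the virtually polycyclic group $\Gamma$.

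\begin{thm}\label{t:points}
Let $\alg A$ be a finite Taylor algebra and let $\Lambda\leq\Gamma$ have finite index. Every $\Lambda$-shift over $\alg A$ contains a periodic point.
\end{thm}

\subsection{Algebras without ternary absorption}
The two statements of this subsection are known~\cite{Zhuk20,BBBKZ,Brady}, and we include their short proofs. The first is the Absorption Theorem of~\cite{BK12} with a bound on the arity.

\begin{thm}\label{t:abs}
Let $\alg A,\alg B$ be finite algebras with a common Taylor term and without proper 3-absorbing subuniverses. Then every linked $R\leq_S\alg A\times\alg B$ equals $A\times B$.
\end{thm}

\begin{proof}
By Theorem~\ref{t:center}, a proper subdirect subuniverse of $\alg A\times\alg B$ or of $\alg A^2$ has no vertex adjacent to the whole opposite side. Suppose that $R$ is linked and proper. Let $T_k\leq\alg A^k$ consist of the tuples whose entries have a common neighbor in $R$.

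If $T_2\neq A^2$, replace $\alg B$ by $\alg A$ and $R$ by the last proper relation among $T_2,\ T_2\circ T_2,\dots$. Thus we may assume that $T_2=A^2$. As no element of $B$ is adjacent to all of $A$, there is a least $k$ with $T_k\neq A^k$, and $k\geq3$. Choose $(a_1,\dots,a_k)\notin T_k$. The relation $\{(x,y):(x,y,a_3,\dots,a_k)\in T_k\}$ is a proper subuniverse of $\alg A^2$. By the minimality of $k$ it is reflexive and contains $\{a_3\}\times A$, a contradiction.
\end{proof}

\begin{lem}\label{l:simple}
Let $\alg S$ be a finite simple Taylor algebra which is not abelian and has no proper 3-absorbing subuniverse.
\begin{enumerate}
\item[(i)] Every $R\leq_S\alg S^2$ is either $S^2$ or the graph of a bijection.
\item[(ii)] If all projections of $R\leq_S\alg S^k$ to two coordinates equal $S^2$, then $R=S^k$.
\end{enumerate}
\end{lem}

\begin{proof}
No power $\alg S^k$ has a proper 3-absorbing subuniverse. Indeed, a nonempty 3-absorbing subuniverse projects onto the first coordinate, and its fibers are 3-absorbing in $\alg S^{k-1}$, so induction applies. By Theorem~\ref{t:abs}, a proper $R\leq_S\alg S^{k-1}\times\alg S$ is not linked. Since $\alg S$ is simple, $R$ is then the graph of a map from $S^{k-1}$ onto $S$. This proves (i).

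Let $R$ be a counterexample to (ii) with the least $k$. Then $k\geq3$, all projections of $R$ to $k-1$ coordinates are full, and so every coordinate is a function of the others. Fixing all but three coordinates gives the graph of a homomorphism $f:\alg S^2\to\alg S$ which is bijective in each argument. For a fixed $c\in S$, the set $f^{-1}(c)$ is the graph of an automorphism $\alpha$. The homomorphism $(x,y)\mapsto f(x,\alpha(y))$ takes the value $c$ exactly on the diagonal. Hence $\alg S$ is abelian, a contradiction.
\end{proof}

\subsection{Helly systems}
In this subsection and the next, $\alg A$ is a finite Taylor algebra and $X$ is a $\Lambda$-shift over $\alg A$ with more than one point. We fix a list $B$ of $X$ of the largest size and put
\[
W=\{v\in V: X_v=B\}.
\]
The set $W$ is a union of finitely many $\Lambda$-orbits. We say that a shift $Y$ \emph{eliminates} $B$ if it is obtained from $X$ by restricting every variable of $W$ to a proper subuniverse of $\alg B$. By the choice of $B$, no subset of such a $Y$ has $B$ as a list.

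\begin{defi}
A \emph{Helly system} assigns to every $v\in W$ a nonempty family $\E_v$ of sets of the form $[v,C]$, with $C$ a proper subuniverse of $\alg B$. We write $\E=\bigcup_v\E_v$ and require that $\E_{gv}=g\E_v$ for all $g\in\Lambda$ and that
\begin{enumerate}
\item[(H1)] if $E\in\E_u$ and $E'\in\E_v$ are disjoint, then $E\in\E_v$;
\item[(H2)] every subfamily of $\E$ whose members pairwise intersect has a common point.
\end{enumerate}
\end{defi}

By compactness, it is enough to check (H2) for finite subfamilies. The next proposition is the step that uses absorption.

\begin{prop}\label{p:cases}
Suppose that $X$ carries a $\Lambda$-invariant probability measure $\mu$ of full support. Then there is a Helly system, or $\alg B$ has a $p$-affine quotient for some prime $p$.
\end{prop}

\begin{proof}
Assume first that $\alg B$ has a proper 3-absorbing subuniverse with respect to a term $t$. Let $\mathcal C$ be the family of all proper subuniverses of $\alg B$ that are 3-absorbing with respect to this $t$. For $v\in W$, let $\E_v$ consist of the sets of the largest measure among the sets $[v,C]$ with $C\in\mathcal C$. Since $\mu$ is invariant, $\E_{gv}=g\E_v$. Note that every member of $\E$ is 3-absorbing in $X$ with respect to $t$.

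To check (H1), let $E\in\E_u$ and $E'\in\E_v$ be disjoint, and let $C$ be the projection of $E$ to the variable $v$. As $E$ absorbs $X$ and $X_v=B$, the subuniverse $C$ absorbs $\alg B$ with respect to $t$. It is proper, because it is disjoint from the projection of $E'$ to $v$. Thus $C\in\mathcal C$ and
\[
\mu(E)\leq\mu([v,C])\leq\mu(E').
\]
By symmetry $\mu(E')\leq\mu(E)$, so both inequalities are equalities. In particular $[v,C]\in\E_v$. The set $[v,C]\setminus E$ is open and has measure zero, so it is empty. Hence $E=[v,C]\in\E_v$.

To check (H2), let $E_1,\dots,E_k\in\E$ pairwise intersect, with $k\geq3$. By induction on $k$, for $i=1,2,3$ there is a point $x^i$ lying in all $E_j$ with $j\neq i$. Then $t(x^1,x^2,x^3)$ lies in all $E_j$.

Now assume that $\alg B$ has no proper 3-absorbing subuniverse. Let $\alg S=\alg B/\theta$ for a maximal congruence $\theta\neq B^2$. If $\alg S$ is abelian, then it is $p$-affine. Otherwise Lemma~\ref{l:simple} applies to $\alg S$, since preimages of 3-absorbing subuniverses are 3-absorbing. Let $\E_v$ be the partition of $X$ into the sets $[v,C]$, where $C$ is a $\theta$-block. By Lemma~\ref{l:simple}(i), for $u,v\in W$ either $\E_u=\E_v$, or the image of $X$ in $S^{\{u,v\}}$ is full. This gives (H1). Distinct intersecting members of $\E$ belong to distinct partitions, so (H2) follows from Lemma~\ref{l:simple}(ii).
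\end{proof}

\begin{lem}\label{l:select}
Let $(\E_v)$ be a Helly system. Let $\Lambda'\leq\Lambda$ be a subgroup of finite index such that $E\cap gE\neq\emptyset$ for all $E\in\E$ and $g\in\Lambda'$. Then some $\Lambda'$-shift eliminates $B$.
\end{lem}

\begin{proof}
Order the $\Lambda'$-orbits of $\E$ linearly. Say that $E\in\E_v$ \emph{wins at} $v$ if its orbit is the greatest among the orbits that meet $\E_v$. Suppose that $E$ wins at $u$, that $E'$ wins at $v$, and that $E\cap E'=\emptyset$. By (H1) both sets belong to $\E_u$ and to $\E_v$. So they lie in the same orbit, contrary to the assumption on $\Lambda'$.

The winning sets therefore pairwise intersect, and by (H2) their intersection $Y$ is nonempty. The family of winning sets is $\Lambda'$-invariant, and some set wins at every $v\in W$. Hence $Y$ is a $\Lambda'$-shift that eliminates $B$.
\end{proof}

\begin{lem}\label{l:separate}
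For every Helly system there is a subgroup $\Lambda'$ as in Lemma~\ref{l:select}.
\end{lem}

\begin{proof}
By (H1), any two disjoint members of $\E$ lie in a common $\E_v$. So the pairs of disjoint members fall into finitely many $\Lambda$-orbits. Choose one pair from each orbit.

If a chosen pair has the form $(E,gE)$ with $g\in\Lambda$, then $g$ is not in the stabilizer $H$ of $E$. By (G2) there is a normal subgroup $K\leq\Lambda$ of finite index with $g\notin KH$, which means that $gE$ is not in the $K$-orbit of $E$. Let $\Lambda'$ be the intersection of these finitely many subgroups $K$. No chosen pair lies within one $\Lambda'$-orbit. As $\Lambda'$ is normal in $\Lambda$, the same holds for all translates of the chosen pairs.
\end{proof}

\subsection{Affine quotients}\label{ss:affine}
Suppose that $\alg S=\alg B/\theta$ is $p$-affine. For $v\in W$ and a linear form $\lambda:S\to\F_p$, define a function $\lambda_v:X\to\F_p$ by $\lambda_v(x)=\lambda(x_v/\theta)$. Let $M$ be the vector space spanned by all the $\lambda_v$ and the constant function $1$. With the action $(gf)(x)=f(g^{-1}x)$, it is a finitely generated $\F_p\Lambda$-module.

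\begin{lem}\label{l:affine}
Let $\Lambda'\leq\Lambda$ have finite index, and let $\varphi:M\to\F_p$ be a $\Lambda'$-invariant linear map with $\varphi(1)=1$. Then some $\Lambda'$-shift eliminates $B$.
\end{lem}

\begin{proof}
For $v\in W$, let $s_v\in S$ be the vector with $\lambda(s_v)=\varphi(\lambda_v)$ for all $\lambda$. We regard $s_v$ as a $\theta$-block and put $Y=\bigcap_{v\in W}[v,s_v]$. This is a closed $\Lambda'$-invariant subuniverse, and it remains to see that it is nonempty.

Let $U\subseteq W$ be finite. The image of $X$ in $S^U$ is an affine subspace, so it is the solution set of the affine equations it satisfies. Each such equation is a linear dependence in $M$ between functions $\lambda_v$ and $1$. Applying $\varphi$ shows that $(s_v)_{v\in U}$ satisfies it too. Hence $\bigcap_{v\in U}[v,s_v]\neq\emptyset$, and $Y\neq\emptyset$ by compactness.
\end{proof}

\subsection{Proof of Theorem~\ref{t:points}}
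We first provide the measure required by Proposition~\ref{p:cases}.

\begin{claim}\label{c:support}
Every $\Lambda$-shift $X$ contains a $\Lambda$-shift that carries an invariant probability measure of full support.
\end{claim}

\begin{proof}
Invariant probability measures on $X$ exist by (G1). For each basic open set that has positive measure in one of them, choose one such measure. Let $\mu$ be a convex combination, with positive coefficients, of these countably many measures. Its support $Z$ is closed and invariant, and contains the support of every invariant probability measure. If $f$ is a $k$-ary operation of $\alg A$, then the image of the product measure $\mu^k$ under $f$ is invariant, and its support contains $f(Z^k)$. Hence $Z$ is a subuniverse.
\end{proof}

Let $X$ be a $\Lambda$-shift, and replace it by the shift from Claim~\ref{c:support}. If $X$ is a single point, this point is periodic. Otherwise choose a largest list $B$ and apply Proposition~\ref{p:cases}.

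If there is a Helly system, Lemmas~\ref{l:select} and~\ref{l:separate} give a shift that eliminates $B$. If $\alg B$ has a $p$-affine quotient, then by (G3) the module $M$ has a submodule $M'$ of finite index with $1\notin M'$. Choose a linear map $\varphi$ with $\varphi(M')=0$ and $\varphi(1)=1$. A subgroup of finite index acts trivially on the finite module $M/M'$ and therefore fixes $\varphi$. Now Lemma~\ref{l:affine} gives a shift that eliminates $B$.

We repeat this round with the new shift and the new subgroup. An eliminated list never reappears, so after at most $2^{|A|}$ rounds we reach a single point. \qed

\medskip
Cyclic terms restrict the periods that are needed. Call a positive integer \emph{smooth} if it has no prime factor greater than $|A|$.

\begin{cor}\label{c:smooth}
Let $\Gamma=\Z^d$, let $\alg A$ be a finite Taylor algebra and let $m$ be smooth. Every $(m\Z)^d$-shift $X$ over $\alg A$ contains a point with a smooth period.
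\end{cor}

\begin{proof}
By Theorem~\ref{t:points}, some $x\in X$ has a period $N$ divisible by $m$. Suppose that $N=pN'$ for a prime $p>|A|$. Then $m$ divides $N'$. Let $c$ be a cyclic term of arity $p$, and let $g$ be the translation by $N'$ along the first axis. The point $c(x,gx,\dots,g^{p-1}x)$ lies in $X$, and it is fixed by $g$ and by every translation that fixes $x$. Treating the other axes in turn, we obtain a point with period $N'$. We repeat until the period is smooth.
\end{proof}

\section{The dichotomy for periodic CSP}\label{s:dich}

The next theorem applies in particular to $\Gamma=\Z^d$ for every $d\geq2$.

\begin{thm}\label{t:dich}
Let $\rel D$ be a finite core and let $\Gamma$ be a virtually polycyclic group that is not virtually cyclic. The following are equivalent.
\begin{itemize}
\item $\rel D$ is Taylor;
\item every satisfiable periodic instance over $\rel D$ has a periodic solution;
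\item $\CSP_\Gamma(\rel D)$ is decidable.
\end{itemize}
If these conditions fail, then $\CSP_\Gamma(\rel D)$ is $\Pi^0_1$-complete.
\end{thm}

\subsection{Reduction from periodic 3-SAT}
The following lemma is the usual hardness reduction of~\cite{BJK05}, arranged so that it commutes with translations.

\begin{lem}\label{l:hard}
If the core $\rel D$ is not Taylor, then periodic 3-SAT over $\Z^d$ reduces in polynomial time to $\CSP_{\Z^d}(\rel D)$.
\end{lem}

\begin{proof}
Take $B$ and $\pi$ from Theorem~\ref{t:nontaylor} for the algebra $\alg D$. We keep the variables of the given formula and add new ones to every cell.

First, each cell $g$ receives variables $(g,a)$, $a\in D$, carrying a copy of $\rel D$. Since $\rel D$ is a core, a solution induces an automorphism $\alpha_g$ on this copy. For each unit vector $e$ and each $a\in D$, we also place a copy of $\rel D$ on the variable $(g+e,a)$ and the variables $(g,b)$ with $b\neq a$. A solution induces a bijection on this copy that agrees with $\alpha_g$ outside $a$, and hence also at $a$. It follows that all $\alpha_g$ are equal. After composing the solution with their inverse, we may assume that every variable $(g,a)$ has the value $a$.

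Next, let $R\subseteq\{0,1\}^3$ be the relation of a clause. Its preimage $\pi^{-1}(R)$ is a subuniverse of $\alg D^3$. Write the tuples of $\pi^{-1}(R)$ as the rows of a $k\times3$ matrix. Its columns $c_1,c_2,c_3\in D^k$ are distinct and not constant. As $f$ ranges over the idempotent $k$-ary polymorphisms, the triple $(f(c_1),f(c_2),f(c_3))$ ranges exactly over $\pi^{-1}(R)$.

We replace the translate of the clause by $g$ with a copy of $\rel D^k$. In this copy, $c_1,c_2,c_3$ are the three variables of the translated clause, each constant tuple $(a,\dots,a)$ is the variable $(g,a)$, and the other elements are new variables in the cell $g$. Applying $\pi$ to a solution of the resulting periodic instance satisfies all clauses. Conversely, any lift along $\pi$ of a satisfying assignment extends to a solution.
\end{proof}

\subsection{The proof}
The first condition of Theorem~\ref{t:dich} implies the second by Theorem~\ref{t:points}.

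The second implies the third by Wang's argument. By compactness, an instance is unsatisfiable if and only if some finite set of its translated constraints is. By (G4) we can search for such a set, so the problem is in $\Pi^0_1$. A periodic solution is the same as a solution of the finite instance obtained by replacing $\Gamma$ with one of its finite quotients. These quotients can be enumerated, since $\Gamma$ is finitely presented. Under the second condition, one of the two searches terminates.

Finally, suppose that $\rel D$ is not Taylor. The domino problem is $\Pi^0_1$-complete~\cite{Berger}, and a tile set is directly expressed by a periodic 3-SAT formula over $\Z^2$. By Lemma~\ref{l:hard}, $\CSP_{\Z^2}(\rel D)$ is $\Pi^0_1$-hard. By (G4) we have $\Z^2\leq\Gamma$. An instance over $\Z^2$, read as an instance over $\Gamma$, is a disjoint union of copies of itself, one on each left coset of $\Z^2$. Hence $\CSP_\Gamma(\rel D)$ is $\Pi^0_1$-complete, and the third condition fails. \qed

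\section{Short periods in dimension one}\label{s:one}

In this section $\Gamma=\Z$. Every satisfiable instance now has a periodic solution, but the least period may be exponential in $n$. We show that this does not happen for Taylor templates.

If $x,y\in A^V$ agree on the cell $u$, their \emph{splice} at $u$ is the point equal to $x$ on the cells $\leq u$ and to $y$ on the cells $\geq u$. A shift is \emph{Markov} if it is closed under splices.

\begin{thm}\label{t:short}
For every finite Taylor algebra $\alg A$ there is a constant $\kappa$ such that every Markov $\Z$-shift over $\alg A$, with $n$ variables in a cell, contains a point with period at most $(2n)^\kappa$.
\end{thm}

\subsection{Proof of Theorem~\ref{t:short}}
We may assume that $|A|\geq2$, and we put $\ell=n\log_2|A|$. We repeat the rounds from the proof of Theorem~\ref{t:points}, this time estimating the index. At the start of a round we have a Markov $m\Z$-shift $X$ with $m$ smooth. Initially $m=1$. We denote by $\tau$ the translation by $m$.

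\begin{claim}\label{c:dense}
The closure $X^*$ of the set of points of $X$ with a smooth period is a Markov $m\Z$-shift, and it carries an invariant probability measure of full support.
\end{claim}

\begin{proof}
The set $X^*$ is nonempty by Corollary~\ref{c:smooth}. It is invariant, and it is a subuniverse because finitely many points with smooth periods have a common smooth period. For the measure, take a convex combination, with positive coefficients, of the uniform measures on the countably many orbits of such points.

Let $x,y\in X^*$ agree on the cell $u$, and let $k\geq1$. Choose $x',y'\in X$ with a common smooth period $N\geq k$ that agree with $x$ and $y$, respectively, on the cells from $u-k$ to $u+k$. Then $x'$ and $y'$ agree on all cells in $u+N\Z$. Let $z$ be the point of period $2N$ that equals $x'$ on the cells from $u-N$ to $u$, and $y'$ on the cells from $u$ to $u+N$. It is a limit of repeated splices of $x'$ and $y'$, so $z\in X$. Since $2N$ is smooth, $z\in X^*$. As $k\to\infty$, these points converge to the splice of $x$ and $y$.
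\end{proof}

We replace $X$ by $X^*$. If $X$ is now a single point, it has period $m$ and we stop. Otherwise we choose $B$ and $W$ as in Section~\ref{s:points}, and Proposition~\ref{p:cases} applies. Both of its cases rely on the following count.

\begin{claim}\label{c:cut}
Suppose that a function $f$ on $X$ is determined by the cells $\leq u$ and is also determined by the cells $\geq u$. Then $f$ takes at most $2^\ell$ values.
\end{claim}

\begin{proof}
If $x$ and $y$ agree on the cell $u$ and $z$ is their splice, then $f(x)=f(z)=f(y)$. So $f$ is determined by the cell $u$, which has at most $|A|^n=2^\ell$ possible contents.
\end{proof}

\begin{claim}\label{c:affine}
Suppose that $\alg B$ has a $p$-affine quotient, and let $q$ be the least power of $p$ greater than $\ell$. Then some $qm\Z$-shift eliminates $B$.
\end{claim}

\begin{proof}
Let $M$ be the module from Subsection~\ref{ss:affine}. By Lemma~\ref{l:affine} it suffices to find a linear map $\varphi$ with $\varphi(1)=1$ that vanishes on $(\tau^q-1)M=(\tau-1)^qM$. So we have to show that $1\notin(\tau-1)^qM$.

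Suppose that $(\tau-1)^qf=1$, and put $f_i=(\tau-1)^if$. Then $f_q=1$ and $f_{q+1}=0$, so $f_0,\dots,f_{q-1},1$ are linearly independent. The image of $X$ under $(f_0,\dots,f_{q-1})$ is an affine subspace of $\F_p^q$, and by this independence it is all of $\F_p^q$.

On the other hand, each $f_i$ depends on finitely many cells and is fixed by $\tau^{pq}$, because $\tau^{pq}-1=(\tau-1)^{pq}$. It is therefore determined by the cells $\leq0$, and also by the cells $\geq0$. Claim~\ref{c:cut} gives $p^q\leq2^\ell$, a contradiction.
\end{proof}

Now suppose that there is a Helly system. Put $\Delta=4^{|A|}nm$ and $b=(3\Delta+1)\ell$. For a fixed $E\in\E$, define $h\geq0$ and $J\subseteq\Z$ by
\[
h\Z=\{i:\tau^iE=E\},\qquad J=\{j:E\cap\tau^jE=\emptyset\}.
\]
The set $J$ is a union of cosets of $h\Z$. It satisfies $J=-J$ and does not contain $0$.

\begin{claim}\label{c:conflict}
Every coset of $h\Z$ contained in $J$ has an element of absolute value at most $b$.
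\end{claim}

\begin{proof}
We first show that $J$ consists of at most $\Delta$ cosets. If $j\in J$, then by (H1) there are $v\in W$ and $C,C'\subseteq A$ with
\begin{equation}\label{e:share}
E=[v,C],\qquad \tau^jE=[v,C'].
\end{equation}
The coset of $j$ is determined by $C$, $C'$ and the $\tau$-orbit of $v$, and there are at most $nm$ such orbits.

Let $j\in J$ have the least absolute value in its coset. As $J=-J$, we may assume that $j>0$. The numbers $1,\dots,j$ then lie in distinct cosets of $h\Z$. Take $v,C,C'$ as in~\eqref{e:share}, and let $u$ be the cell of $v$. For $1\leq i\leq j$ we have
\[
\tau^iE=[\tau^iv,C]=[\tau^{i-j}v,C'].
\]
So membership in $\tau^iE$ is determined by the cells $\geq u$, and also by the cells $\leq u$. By Claim~\ref{c:cut}, the points of $X$ have at most $2^\ell$ different patterns of membership in the sets $\tau E,\dots,\tau^jE$.

Choose greedily a set $I\subseteq\{1,\dots,j\}$ such that no difference of two distinct elements of $I$ lies in $J\cup(J+j)\cup(J-j)$. Each chosen element excludes at most $3\Delta$ others, so $|I|\geq j/(3\Delta+1)$. Let $I'\subseteq I$ be arbitrary. By the choice of $I$, the sets $\tau^iE$ for $i\in I'$ and $\tau^{i+j}E$ for $i\in I\setminus I'$ pairwise intersect. By (H2) they have a common point $x$. Since $\tau^iE$ and $\tau^{i+j}E$ are disjoint, $I'=\{i\in I:x\in\tau^iE\}$. Thus at least $2^{|I|}$ patterns occur. We conclude that $|I|\leq\ell$, and so $j\leq b$.
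\end{proof}

\begin{claim}\label{c:helly}
For each prime $p\leq|A|$ take the least power of $p$ greater than $b$, and let $q$ be the product of these powers. Then some $qm\Z$-shift eliminates $B$.
\end{claim}

\begin{proof}
By Lemma~\ref{l:select} it suffices to show that $q\Z\cap J=\emptyset$ for every $E\in\E$. Suppose that $q\Z$ meets a coset $j+h\Z\subseteq J$. Then $\gcd(q,h)$ divides $j$, and by Claim~\ref{c:conflict} we may assume that $0<|j|\leq b$.

The set $E$ is nonempty and open in $X=X^*$, so it contains a point fixed by $\tau^N$ for some smooth $N$. This point lies in all the sets $\tau^{kN}E$. Hence $N\Z\cap J=\emptyset$, and so $\gcd(N,h)$ does not divide $j$. It follows that there are a prime $p\leq|A|$ and an exponent $a$ such that $p^a$ divides $h$ and does not divide $j$, while $p^{a-1}$ divides $j$. As $p^{a-1}\leq|j|\leq b$, the number $p^a$ divides $q$. Thus $p^a$ divides $\gcd(q,h)$ and therefore $j$, a contradiction.
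\end{proof}

In Claims~\ref{c:affine} and~\ref{c:helly} the number $q$ is smooth, and it is bounded by a polynomial in $n$ and $m$ that depends only on $|A|$. The new shift arises from $X$ by restricting single variables, so it is again Markov. We can therefore start the next round with $qm$ in place of $m$. There are at most $2^{|A|}$ rounds, so the final value of $m$ is bounded by a polynomial in $n$. \qed

\subsection{Consequences of Theorem~\ref{t:short}}
We obtain the second dichotomy.

\begin{thm}\label{t:one}
Let $\rel D$ be a finite core. If $\rel D$ is Taylor, then $\CSP_\Z(\rel D)$ is solvable in polynomial time. Otherwise it is PSPACE-complete.
\end{thm}

\begin{proof}
By merging blocks of consecutive cells, which enlarges the instance polynomially, we may assume that every constraint lies within two consecutive cells. The solutions, if there are any, then form a Markov $\Z$-shift over $\alg D$.

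Let $\rel D$ be Taylor. By Theorem~\ref{t:short}, the instance is satisfiable if and only if its quotient modulo some $N\leq(2n)^\kappa$ is. These quotients are finite instances of $\CSP(\rel D)$ of polynomial size, and there are polynomially many of them. Each can be solved in polynomial time by the theorem of Bulatov and Zhuk~\cite{Bul17,Zhuk20}.

For any $\rel D$, the instance is satisfiable if and only if the digraph on $D^n$ of admissible pairs of consecutive cells has a directed cycle. This can be tested in polynomial space. Periodic 3-SAT over $\Z$ is PSPACE-hard~\cite{Orlin,MHRS}: consecutive cells can encode the steps of a space-bounded machine which carries a step counter, restarts when it accepts, and has no next step when it rejects or the counter overflows. If $\rel D$ is not Taylor, Lemma~\ref{l:hard} transfers this hardness to $\CSP_\Z(\rel D)$.
\end{proof}

\subsection{Limits of the results}
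Some assumption on the group is necessary in Theorem~\ref{t:points}. Consider the orientations of the Cayley tree of the free group on two generators in which every vertex has at most one outgoing edge. They are the solutions of a satisfiable periodic 2-SAT instance, so they are closed under the majority operation. None of them is periodic, because a finite quotient of the tree has twice as many edges as vertices.

The density of periodic points, which holds for group shifts~\cite{KS}, does not extend to Taylor shifts. The nondecreasing sequences in $\{0,1\}^\Z$ are closed under both lattice operations, and only the two constant ones are periodic.

Finally, for $d\geq2$ we prove decidability but give no bound on the running time. A polynomial bound on the period, for a fixed Taylor template and a fixed $d$, would place $\CSP_{\Z^d}(\rel D)$ in P by the argument of Theorem~\ref{t:one}. We do not know whether such a bound holds.

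\end{document}
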